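# De Giorgi's structure theorem and the $L^1$ theory of BV functions on configuration spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bruè and Suzuki proved a Gauss–Green formula for square-integrable BV functions on the Poisson configuration space. They also identified the perimeter with a codimension-one measure on the reduced boundary. We extend their BV theory to $L^1$ and prove the geometric half of De Giorgi's theorem: the reduced boundary is countably $C^1$-rectifiable, and the Gauss–Green field is its normal. The main tool is a dimension-free Lusin–Lipschitz inequality for BV functions. The same proof shows that sets of finite perimeter in Wiener space are Lipschitz and $C^1$-rectifiable, which settles a question left open by Ambrosio, Miranda and Pallara.

## 1. Introduction

### 1.1 Setting

Let $\Upsilon$ be the space of locally finite sums of Dirac masses on $\mathbb R^n$, with the vague topology. Let $\pi$ be the Poisson measure with Lebesgue intensity. We allow multiple points, but $\pi$ and all variation measures below are carried by simple configurations. We write $\gamma(f)=\int f\,d\gamma$, and $B_r$ is the open ball of radius $r$ about $0$.

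A *labelling* of $\gamma$ is a sequence $\mathbf x=(x_i)$ with $[\mathbf x]:=\sum_i\delta_{x_i}=\gamma$. Let $\ell^2$ be the Hilbert space of square-summable sequences in $\mathbb R^n$ with the same index set. The transport distance is
$$d([\mathbf x],\gamma')=\inf\{|h|:\ h\in\ell^2,\ [\mathbf x+h]=\gamma'\}\in[0,\infty].$$

A *vector field* is a Borel map $V:\Upsilon\times\mathbb R^n\to\mathbb R^n$. We put $\langle V,W\rangle(\gamma)=\int V\cdot W\,d\gamma$, $|V|^2=\langle V,V\rangle$, and $V(\mathbf x)=(V([\mathbf x],x_i))_i$.

A *cylinder function* is $\Theta=\Phi(\gamma(f_1),\dots,\gamma(f_k))$, with $\Phi\in C_b^\infty$ and inner functions $f_i\in C_c^\infty(\mathbb R^n)$. Its gradient is $\nabla\Theta=\sum_i\partial_i\Phi\,\nabla f_i$. A *cylinder field* is a finite sum $V=\sum_a\Theta_av_a$ with $v_a\in C_c^\infty(\mathbb R^n;\mathbb R^n)$. Its divergence is
$$\operatorname{div}V=\sum_a\big(\langle\nabla\Theta_a,v_a\rangle+\Theta_a\,\gamma(\operatorname{div}v_a)\big).$$
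We say that $V$ is *supported in $B_r$* if all the $v_a$ are.

A *test field* is a cylinder field for which $|V|$ and $\operatorname{div}V$ are bounded. Every cylinder field can be cut off to a test field. Take $\psi\in C_c^\infty(\mathbb R;[0,1])$ equal to $1$ near $0$, and $0\le\phi\in C_c^\infty(\mathbb R^n)$ equal to $1$ on the supports of the $v_a$. Then the test fields $V^{(j)}=\psi(\gamma(\phi)/j)V$ satisfy
$$\operatorname{div}V^{(j)}=\psi(\gamma(\phi)/j)\operatorname{div}V.\tag{1.1}$$

For $F\in L^1(\pi)$ define
$$\mathcal V(F)=\sup\Big\{\int F\operatorname{div}V\,d\pi:\ V\text{ a test field},\ |V|\le1\Big\},$$
$$\mathcal R(F)=\inf\Big\{\liminf_j\int|\nabla\Theta_j|\,d\pi:\ \Theta_j\text{ cylinder},\ \Theta_j\to F\text{ in }L^1\Big\}.$$
Both functionals are lower semicontinuous in $L^1$, and $\mathcal V\le\mathcal R$. If $F\in L^p$ with $p>1$, then (1.1) shows that $\mathcal V(F)$ is the variation defined in [BS]. We set $BV=\{F\in L^1:\mathcal V(F)<\infty\}$. A Borel set $E$ has *finite perimeter* if $1_E\in BV$. The heat semigroup on $\Upsilon$ is denoted by $T_t$.

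### 1.2 Previous results

For $F\in L^2$, Bruè and Suzuki [BS] proved that $\mathcal V(F)=\mathcal R(F)=\lim_{t\to0}\|\nabla T_tF\|_1$. Their main theorem is the Gauss–Green formula for $F\in L^2\cap BV$, together with the identity
$$|D1_E|=\rho^1|_{\partial^*E}.\tag{1.2}$$
Here $\rho^1$ is their codimension-one Poisson measure and $\partial^*E$ is their reduced boundary. They leave the inequality $\mathcal R\le\mathcal V$ open in $L^p$ for $1<p<2$. Their method describes the finite-dimensional sections of $E$, but gives no rectifiability in $\Upsilon$ itself. I know of no later improvement of these results.

The rectifiability problem also arises in Wiener space. There the analogue of (1.2) is due to Hino [H], and density and blow-up theorems were proved in [AF, AFR]. Ambrosio, Miranda and Pallara [AMP] showed that the perimeter is carried by countably many graphs of *Sobolev* functions. Whether Lipschitz graphs suffice was left open; see also the introduction of [CLMN].

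The missing ingredient is a Lusin–Lipschitz approximation at the exponent $1$. In Wiener space such an approximation is known for $W^{1,p}$ with $p>1$ (Ambrosio–Bruè–Trevisan [ABT]) and for gradients in $L\log L$ (Shaposhnikov [S]).

### 1.3 New results

**Theorem A ($L^1$ theory).** Let $F\in L^1(\pi)$.

1. $\mathcal V(F)=\mathcal R(F)=\lim_{t\to0}\mathcal V(T_tF)$.
2. If $F\in BV$, there are a unique finite Borel measure $|DF|$ and a $|DF|$-a.e. unique vector field $\sigma_F$ with $|\sigma_F|=1$ such that
$$\int F\operatorname{div}V\,d\pi=-\int\langle V,\sigma_F\rangle\,d|DF|\quad\text{for all test fields }V.\tag{1.3}$$
Moreover $|DF|(\Upsilon)=\mathcal V(F)$ and $|DF|=\int_{\mathbb R}|D1_{\{F>t\}}|\,dt$.

By (1.1), formula (1.3) extends to every cylinder field for which both integrands are integrable. By uniqueness, for $F\in L^2$ we recover the objects of [BS], up to the sign convention for $\sigma_F$. Uniqueness also gives $\mathcal V(T_tF)=\|\nabla T_tF\|_1$ whenever $T_tF$ is a Sobolev function. So the three definitions of [BS] agree for every $p>1$.

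The extension to $L^1$ is strict. Let $F_j=e^{-\gamma(\phi(\cdot/j))}$ with $0\le\phi\in C_c^\infty$ and $\phi\neq0$. The Poisson Laplace transform gives $\|\nabla F_j\|_1\le Cj^{n/2}\|F_j\|_1$ and $\|F_j\|_p=e^{c_pj^n}\|F_j\|_1$ with $c_p>0$. Hence $\sum_jj^{-n-2}F_j/\|F_j\|_1$ lies in $BV$ but in no $L^p$ with $p>1$.

**Theorem B (Lusin approximation).** For $F\in BV$ and $\lambda>0$ there is a Borel function $G$, $\lambda$-Lipschitz for $d$, with
$$\pi(F\ne G)\le\frac4\lambda\,|DF|(\Upsilon).$$

Call $G:\Upsilon\to\mathbb R$ *of class $C^1$* if it is universally measurable and all the maps $h\mapsto G([\mathbf x+h])$ are Fréchet differentiable on $\ell^2$, with a common bound and a common modulus of continuity for their gradients. We write $\nabla G(\mathbf x)$ for the gradient at $h=0$. We call $\{G=0,\ \nabla G\ne0\}$ a *$C^1$ hypersurface*. In each affine Hilbert space $\mathbf x+\ell^2$ it is a $C^1$ hypersurface in the usual sense.

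**Theorem C (structure theorem).** Let $E\subset\Upsilon$ have finite perimeter and let $\delta>0$. There are a compact set $K$ and a function $G$ of class $C^1$ such that
$$|D1_E|(\Upsilon\setminus K)<\delta,\qquad G=0\ \text{ and }\ \nabla G=\sigma_{1_E}\ \text{ on }K.$$
Hence, by (1.2), $\partial^*E$ is covered up to a $\rho^1$-null set by countably many $C^1$ hypersurfaces, with unit normal $\sigma_{1_E}$.

**Theorem D (Wiener space).** Let $(X,H,\mathsf g)$ be an abstract Wiener space.

1. For $u\in BV(X,\mathsf g)$ and $\lambda>0$ there is a Borel function $v$, $\lambda$-Lipschitz along $H$, with $\mathsf g(u\ne v)\le4|Du|(X)/\lambda$.
2. Let $E$ have finite perimeter and let $\varepsilon>0$. Then $|D1_E|$ is carried by countably many graphs $\{p+g(p)e:p\in\ker\hat e\}$. Here $e\in H$ is a unit vector, $\hat e\in X^*$ extends $\langle e,\cdot\rangle_H$, and $g$ is Borel and $\varepsilon$-Lipschitz along $H\cap\ker\hat e$.
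3. The first assertion of Theorem C holds with $X$ and $H$ in place of $\Upsilon$ and $\ell^2$.

The proofs use Euclidean BV theory [AFP] and Klartag's needle decomposition [K]. Results of [BS] enter only in the semigroup assertion of Theorem A and in the last sentence of Theorem C.

## 2. A dimension-free Lusin inequality

We begin with a lemma that lets us pass to limits without compactness.

**Lemma 2.1.** Let $(Y,m)$ be a finite measure space and let $\mathsf d:Y\times Y\to[0,\infty]$ be symmetric. Let $f,f_j,g_j$ be measurable real functions. Suppose that $f_j\to f$ a.e. and that $\limsup_j|g_j(x)-g_j(y)|\le\mathsf d(x,y)$ for all $x,y$. Then there is a measurable set $A$ with
$$m(Y\setminus A)\le\liminf_jm(f_j\ne g_j),\qquad|f(x)-f(y)|\le\mathsf d(x,y)\quad(x,y\in A).$$

*Proof.* Pass to a subsequence realising the lower limit. Put $u_j=1_{\{g_j<f_j\}}$ and $v_j=1_{\{g_j\le f_j\}}$. By weak compactness in $L^2$ and Mazur's lemma, suitable convex combinations of the tails of the sequence $(u_j,v_j)$ converge a.e. to a pair $(u,v)$ with $0\le u\le v\le1$.

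Discard the null set where this convergence or $f_j\to f$ fails, and let $A_s=\{u<s<v\}$. Then
$$\int_0^1m(A_s)\,ds=\int(v-u)\,dm=\lim_jm(f_j=g_j).$$
So some $A=A_s$ satisfies the measure bound.

Suppose that $x,y\in A$ and $f(x)-f(y)>\mathsf d(x,y)$. For large $j$ we have $(f_j-g_j)(x)>(f_j-g_j)(y)$, hence $v_j(y)\le u_j(x)$. This gives $s<v(y)\le u(x)<s$, a contradiction. ∎

**Proposition 2.2.** Let $U\subset\mathbb R^N$ be open and convex. Let $m=e^{-\Psi}dx$ be a finite measure on $U$, with $\Psi$ smooth and convex on $\mathbb R^N$. For $f\in BV_{\rm loc}(U)$ and $\lambda>0$ there is a $\lambda$-Lipschitz function $g$ with
$$m(f\ne g)\le\frac4\lambda\int_Ue^{-\Psi}\,d|Df|.$$
If $U$, $m$ and $f$ are invariant under a finite group of isometries, then $g$ can be chosen invariant.

We use the following special case of [K, Theorems 1.4 and 1.5].

> **Needle decomposition.** Let $U$ and $m$ be as above, with $U$ bounded and $N\ge2$. Let $\tau\in L^\infty(m)$ have integral zero, and let $g$ maximise $\int\tau u\,dm$ among $1$-Lipschitz functions $u$. Then there is a measurable set $T$ with the following properties.
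>
> - We have $\tau=0$ a.e. outside $T$.
> - On $T$, the relation $|g(x)-g(y)|=|x-y|$ is an equivalence relation. Its classes, called needles, are open segments parametrised by arclength by $t=g$.
> - There is a measurable disintegration $m|_T=\int m_\alpha\,dq(\alpha)$ over the needles. Almost every $m_\alpha$ is a probability measure with a smooth positive log-concave density on its needle, and $\int\tau\,dm_\alpha=0$.

*Proof of Proposition 2.2.* By scaling, take $\lambda=1$. The case $N=0$ is trivial. The case $N=1$ follows from the case $U\times(0,1)$ by Fubini's theorem. So let $N\ge2$. In Steps 1–3, $U$ is bounded and $f$ is smooth near $\overline U$.

*Step 1: best approximation.* By the Arzelà–Ascoli theorem, some $g$ minimises $\|f-g\|_{L^1(m)}$ among $1$-Lipschitz functions. We may assume that the minimum $a$ is positive. Separate the convex set $\{f-u:\operatorname{Lip}u\le1\}$ from the open $L^1$-ball of radius $a$. This gives $\tau$ with $|\tau|\le1$ and
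$$\int\tau(f-u)\,dm\ge a\quad\text{whenever }\operatorname{Lip}u\le1.$$
Taking $u$ constant gives $\int\tau\,dm=0$. Taking $u=g$ gives $\tau(f-g)=|f-g|$ a.e. It follows that $g$ maximises $\int\tau u\,dm$. We apply the needle decomposition and note that $\{f\ne g\}\subset T$ up to a null set.

*Step 2: a sign condition.* We claim that $\int\tau g\,dm_\alpha\ge0$ for a.e. $\alpha$. By Kantorovich duality there is a coupling $\Pi$ of $\tau^+m$ and $\tau^-m$ such that $g(x)-g(y)=|x-y|$ for $\Pi$-a.e. $(x,y)$. Both marginals are carried by $T$, so almost every pair lies on a single needle. For each measurable union $S$ of needles, therefore,
$$\int_S\tau g\,dm=\int_{S\times S}|x-y|\,d\Pi\ge0.$$
This proves the claim.

*Step 3: one needle.* Write $m_\alpha=\rho(t)\,dt$ with $t=g$. Let $M$ be the distribution function, $t_0$ the median, and $c=f(t_0)$. By Steps 1 and 2,
$$\int|f-t|\rho=\int\tau(f-t)\rho\le\int\tau(f-c)\rho\le\int|f-c|\rho .$$
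A median minimises the mean absolute deviation, so
$$\int|t-t_0|\rho\le\int|t-c|\rho\le2\int|f-c|\rho.\tag{2.1}$$

We estimate both ends by standard one-dimensional arguments (compare [Bo]). The function $I=\rho\circ M^{-1}$ is positive and concave on $(0,1)$, because $I'=(\log\rho)'\circ M^{-1}$. Hence $\rho\ge2\rho(t_0)\min(M,1-M)$, and
$$\int|f-c|\rho\le\int|f'|\min(M,1-M)\,dt\le\frac1{2\rho(t_0)}\int|f'|\rho.$$
Since $1/I$ is convex,
$$\int|t-t_0|\rho=\int_0^{1/2}s\Big(\frac1{I(s)}+\frac1{I(1-s)}\Big)ds\ge\frac1{4\rho(t_0)}.$$
Now (2.1) gives $1\le4\int|\nabla f|\,dm_\alpha$. Integrating in $\alpha$ yields
$$m(f\ne g)\le m(T)\le4\int|\nabla f|\,dm.$$

*Step 4: general $U$ and $f$.* Exhaust $U$ by bounded open convex sets $U_j\Subset U$. Choose mollifications $f_j$ with
$$\|f_j-f\|_{L^1(U_j)}\le2^{-j},\qquad\int_{U_j}|\nabla f_j|\,dm\le(1+1/j)\int_Ue^{-\Psi}d|Df|.$$
Take $g_j$ from Steps 1–3 and extend it to a $1$-Lipschitz function on $U$. Set $f_j=g_j$ outside $U_j$. Lemma 2.1 and McShane's extension theorem give the required $g$.

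*Step 5: symmetry.* At each point, arrange the values $g\circ\omega$, with $\omega$ in the group, in increasing order. The resulting functions $g^{(i)}$ are invariant and $1$-Lipschitz. The average over $i$ of $m(f\ne g^{(i)})$ equals $m(f\ne g)$, so one of them satisfies the bound. ∎

## 3. Slices and the Gauss–Green formula

Fix $r>0$. For $z=(k,\eta)$ with $k\ge0$ and $\eta(B_r)=0$, put $U_z=B_r^k$ and $\iota_z(\mathbf x)=[\mathbf x]+\eta$. Then
$$\pi=\int(\iota_z)_\#(d\mathbf x|_{U_z})\,d\nu_r(z),\qquad\nu_r=\sum_{k\ge0}\frac1{k!}\,\delta_k\otimes\pi|_{\{\eta(B_r)=0\}}.$$
For a Borel function $F\in L^1(\pi)$ put $F_z=F\circ\iota_z$ and
$$\mathcal S_r(F)=\int|DF_z|(U_z)\,d\nu_r(z)\in[0,\infty].$$
For a vector field $V$ put $V_z(\mathbf x)=(V(\iota_z\mathbf x,x_i))_{i\le k}$.

Let $V$ be a test field supported in $B_r$. Then $(\operatorname{div}V)_z=\operatorname{div}V_z$, and the $i$-th block of $V_z$ vanishes for $x_i$ near $\partial B_r$. So if $\mathcal S_r(F)<\infty$, integration by parts has no boundary term, and
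$$\int F\operatorname{div}V\,d\pi=-\int\!\!\int_{U_z}V_z\cdot dDF_z\,d\nu_r.\tag{3.1}$$

The next lemma is an $L^1$ version of slicing results in [H, BS], and the gluing argument follows theirs.

**Lemma 3.1.** For $F\in L^1(\pi)$ we have $\mathcal S_r(F)\le\mathcal V(F)$ for all $r$, and $\mathcal S_r(F)\to\mathcal V(F)$ as $r\to\infty$.

*Proof.* By (3.1), $\mathcal V\le\liminf_r\mathcal S_r$. Now fix $r$. We first construct test fields $V_1=0,V_2,\dots$, supported in $B_r$ and with $|V_j|\le1$, such that
$$|DF_z|(U_z)\le\sup_ja_j(z),\qquad a_j(z):=\int_{U_z}F_z\operatorname{div}(V_j)_z\,d\mathbf x.\tag{3.2}$$

Fix $k\ge1$. The variation of a symmetric function on $B_r^k$ can be computed with permutation-equivariant fields. By Weierstrass approximation in $C^1$, it is enough to use a countable family of fields
$$W=\beta(x_1)\cdots\beta(x_k)\,P(\mathbf x),\qquad\sup|W|<1,$$
where $\beta\in C_c^\infty(B_r)$ and $P$ is an equivariant polynomial field.

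Power sums generate the symmetric polynomials in vector variables. The block $P_1$ is symmetric in $x_2,\dots,x_k$, so it is a polynomial in $x_1$ and the sums $\sum_ix_i^\alpha$. Likewise, $\prod_i\beta(x_i)$ is a polynomial in the sums $\sum_i\beta(x_i)^j$. Cut off the monomials outside $\operatorname{supp}\beta$. This gives a field $V=\sum_a\Phi_a(\gamma(f_1),\dots)v_a$, with polynomials $\Phi_a$ and $f_i,v_a\in C_c^\infty(B_r)$, such that $V_{(k,\eta)}=W$ for every $\eta$.

Multiply $V$ by $\zeta(|V|^2)\,\psi(\gamma(\phi)/j)$. Here $\zeta$ is a smooth cut-off equal to $1$ on $[0,\sup|W|^2]$ and to $0$ on $[1,\infty)$, the function $0\le\phi\in C_c^\infty(B_r)$ equals $1$ on all the supports involved, and $j$ is large. The result is a test field of norm at most $1$ with the same slices $V_{(k,\eta)}$. Listing these fields for all $k$ and $W$ gives (3.2).

Now fix $J$. For $j\le J$, let $C_j$ be the set of $z$ for which $j$ is the first index attaining $\max_{i\le J}a_i(z)$. Choose $s<r$ such that $V_1,\dots,V_J$ are supported in $B_s$.

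The map $z(\gamma)=(\gamma(B_r),\gamma|_{B_r^c})$ is measurable with respect to the variables $\gamma(f)$, where $f\in C_c^\infty$ is constant on $B_s$. So the functions $1_{C_j}(z(\gamma))$ are a.e. limits of cylinder functions $\Theta_j\in[0,1]$ with such inner functions. Replacing $\Theta_j$ by $\Theta_j\prod_{i<j}(1-\Theta_i)$, we may assume $\sum_j\Theta_j\le1$.

Then $\sum_j\Theta_jV_j$ is a test field of norm at most $1$, with divergence $\sum_j\Theta_j\operatorname{div}V_j$. Dominated convergence gives $\int\max_{j\le J}a_j\,d\nu_r\le\mathcal V(F)$. Let $J\to\infty$. ∎

**Proof of Theorem A(2).** We first record a density fact. Let $m$ be a finite Borel measure on $\Upsilon$ and let $r\le\infty$. Then test fields supported in $B_r$ are dense, for the norm $(\int|V|^2dm)^{1/2}$, among the square-integrable fields that vanish for $x\notin B_r$. Indeed, a field $W$ orthogonal to all $\Theta\,\psi(\gamma(\phi)/j)\,v$ satisfies $\langle W,v\rangle=0$ $m$-a.e. for each $v\in C_c^\infty(B_r;\mathbb R^n)$. Taking a countable dense set of $v$ gives $W=0$.

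Let $F\in BV$ and put $\mu_r=\int(\iota_z)_\#|DF_z|\,d\nu_r$. Differentiation of measures gives a jointly Borel, equivariant version of $dDF_z/d|DF_z|$. It defines a vector field $\sigma_r$ that vanishes outside $B_r$ and has $|\sigma_r|=1$ $\mu_r$-a.e. The right side of (3.1) equals $-\int\langle V,\sigma_r\rangle\,d\mu_r$.

Let $s<r$. By (3.1) and density,
$$\int\langle V,\sigma_s\rangle\,d\mu_s=\int\langle V,\sigma_r\rangle\,d\mu_r$$
for every $V$ that vanishes outside $B_s$ and has $|V|$ bounded. Taking $V=1_A\sigma_s$ gives $\mu_s(A)\le\mu_r(A)$. Thus $\mu_r$ increases to a measure $\mu$, and $\mu(\Upsilon)=\mathcal V(F)$ by Lemma 3.1.

For test fields we have $|\int F\operatorname{div}V\,d\pi|\le\int|V|\,d\mu$. The Riesz representation theorem in Hilbert space gives a field $\sigma$ such that $(\mu,\sigma)$ satisfies (1.3) and $\int|\sigma|^2d\mu\le\mu(\Upsilon)$. Also $\mu(\Upsilon)=\mathcal V(F)\le\int|\sigma|\,d\mu$. Hence $|\sigma|=1$ a.e.

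If $(\mu',\sigma')$ is another such pair, density with respect to $\mu+\mu'$ gives $\sigma\mu=\sigma'\mu'$. Taking norms proves uniqueness.

The Euclidean coarea formula on the slices gives the coarea formula for each $\mu_r$. By Lemma 3.1 and Fatou's lemma, almost every set $\{F>t\}$ has finite perimeter. Monotone convergence then gives the coarea formula for $\mu$. ∎

We note two consequences of the proof. First, by density,
$$\int\langle V,\sigma_F\rangle\,d|DF|=\int\langle V,\sigma_r\rangle\,d\mu_r=\int\!\!\int_{U_z}V_z\cdot dDF_z\,d\nu_r\tag{3.3}$$
for every vector field $V$ that vanishes outside $B_r$ and has $|V|$ bounded.

Second, $|DF|$ is carried by simple configurations, because $|DF_z|(\{x_i=x_j\})=0$ for $i\ne j$. For $n\ge2$ this set has codimension at least $2$. For $n=1$ it is a hyperplane on which the two traces of the symmetric function $F_z$ agree.

## 4. Relaxation and Lusin approximation on $\Upsilon$

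### 4.1 A resampling operator

A function of $\gamma|_{B_r}$ usually jumps when a point crosses $\partial B_r$. We remove these jumps by random thinning.

Fix smooth $a,b:\mathbb R^n\to[0,1]$ with $a^2+b^2=1$, $a\in C_c^\infty(B_1)$, and $a=1$ on $B_{1/2}$. Let $L$ be the Lipschitz constant of $(a,b)$, and put $\theta(x)=a(x/r)^2$. Define
$$P_rG(\gamma)=\mathbb E\,G(\gamma^\theta+\xi).$$
Here $\gamma^\theta$ keeps each point $x$ of $\gamma$ independently with probability $\theta(x)$, and $\xi$ is an independent Poisson process of intensity $1-\theta$.

The operator $P_r$ preserves $\pi$ and fixes functions of $\gamma|_{B_{r/2}}$. So it is a contraction on $L^1(\pi)$ and tends strongly to the identity as $r\to\infty$. The function $P_rG$ depends only on the points in $\operatorname{supp}\theta\subset B_r$.

Let $d_0\ge d$ be defined like $d$, but using only finitely supported $h$. Let $\mathcal A_r$ be the linear span of the functions
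$$e_f(\gamma)=\prod_{x_i\in B_r}f(x_i),\qquad f\in C^\infty(\mathbb R^n),\quad0<f\le1\text{ on }\overline B_r.$$

**Lemma 4.1.**

1. If $G$ is bounded, universally measurable and $\lambda$-Lipschitz for $d_0$, then $P_rG$ is Borel and $(\lambda+2L\sup|G|/r)$-Lipschitz for $d$.
2. If $G\in\mathcal A_r$, then $P_rG$ is a cylinder function and $\|\nabla P_rG\|_1\le\mathcal S_r(G)+2L\|G\|_2/r$.

*Proof.* For $\mathbf x\in(\mathbb R^n)^k$,
$$P_rG([\mathbf x])=\sum_{J\subset\{1,\dots,k\}}q_J(\mathbf x)^2\,\mathbb E\,G([\mathbf x_J]+\xi),\qquad q_J=\prod_{i\in J}a(x_i/r)\prod_{i\notin J}b(x_i/r).\tag{4.1}$$
The vector $q=(q_J)_J$ is the tensor product of the unit vectors $(a,b)(x_i/r)$. So $|q|=1$, and its derivatives with respect to different points are orthogonal. Hence $q$ is $(L/r)$-Lipschitz, independently of $k$.

(1) We have $\sum_J|q_J(\mathbf x)^2-q_J(\mathbf y)^2|\le2|q(\mathbf x)-q(\mathbf y)|$. This gives the Lipschitz bound on each $(\mathbb R^n)^k$. That suffices, because for $h\in\ell^2$ only finitely many indices have $x_i$ or $x_i+h_i$ in $B_r$. On $\{\gamma(B_r)=k\}$, the function $P_rG$ is a continuous function of the $k$ points in $B_r$, so it is Borel.

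(2) The function $P_re_f$ is a constant multiple of $\exp\gamma(\log(1-\theta+\theta f))$. The exponent is nonpositive, so this is a cylinder function. Let $\nabla_r$ denote the gradient with respect to the points in $B_r$. Differentiating (4.1) on $B_r^k$ and using the Cauchy–Schwarz inequality gives
$$|\nabla P_rG|\le P_r|\nabla_rG|+\frac{2L}r(P_rG^2)^{1/2}.$$
Integrate with respect to $\pi$. ∎

### 4.2 Proof of Theorem A(1)

We must show $\mathcal R(F)\le\mathcal V(F)$ for $F\in BV$. Truncation does not increase $\mathcal S_r$, hence does not increase $\mathcal V$. So we may assume that $F$ is bounded.

Let $F^r$ be the conditional expectation of $F$ given $\gamma|_{B_r}$. Then $F^r\to F$ in $L^1$, and $\mathcal S_r(F^r)\le\mathcal S_r(F)\le\mathcal V(F)$ by convexity. The function $F^r$ is given by uniformly bounded symmetric functions $f_k\in BV(B_r^k)$.

Replace $f_k$ by $0$ for large $k$. Approximate the remaining $f_k$ by symmetric polynomials, using dilation, mollification and Weierstrass approximation. This gives a function $G_r$ with
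$$\|G_r-F^r\|_2<1/r,\qquad\mathcal S_r(G_r)<\mathcal V(F)+1/r.\tag{4.2}$$

By polarisation, $G_r$ is a finite linear combination of functions $1_{\{\gamma(B_r)=k\}}e_f$, where $f$ is a polynomial with $0<f\le1$ on $\overline B_r$. For $|t|\le1$ the power series
$$e_{tf}=\sum_kt^k\,1_{\{\gamma(B_r)=k\}}e_f$$
converges absolutely in the norm $\|\cdot\|_2+\mathcal S_r$. By the Hahn–Banach theorem, its coefficients lie in the closed span of $\{e_{tf}:0<t\le1\}$. We may therefore take $G_r\in\mathcal A_r$ in (4.2).

The cylinder functions $P_rG_r$ tend to $F$ in $L^1$. By Lemma 4.1(2), $\limsup_r\|\nabla P_rG_r\|_1\le\mathcal V(F)$. Thus $\mathcal R=\mathcal V$.

Finally, for a cylinder function $\Theta$, the function $T_t\Theta$ belongs to $H^{1,2}$ and satisfies $|\nabla T_t\Theta|\le T_t|\nabla\Theta|$ [BS, §5.4]. So $\mathcal V(T_t\Theta)\le\|\nabla\Theta\|_1$. Lower semicontinuity gives both $\mathcal V(T_tF)\le\mathcal R(F)$ and $\mathcal V(F)\le\liminf_{t\to0}\mathcal V(T_tF)$. ∎

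### 4.3 Proof of Theorem B

We prove a version with an extra Euclidean variable. Let $Q'$ be a bounded open cube of any dimension, possibly a point. Put $Y=Q'\times\Upsilon$ and $m=dy\otimes\pi$. Extend $d$ and $d_0$ to $Y$ as $\ell^2$-products with the Euclidean distance. Lemma 4.1(1) holds on $Y$ with the same proof, with $P_r$ acting on the second variable.

For a Borel function $w\in L^1(m)$ put $w_z(y,\mathbf x)=w(y,\iota_z\mathbf x)$ and
$$\mathcal S_r(w)=\int|Dw_z|(Q'\times U_z)\,d\nu_r,\qquad\mathcal S(w)=\liminf_{r\to\infty}\mathcal S_r(w).$$
By Lemma 3.1, Theorem B is the case of the next proposition in which $Q'$ is a point.

**Proposition 4.2.** For each $\lambda>0$ there is a Borel function $g$ on $Y$, $\lambda$-Lipschitz for $d$, with $m(w\ne g)\le4\mathcal S(w)/\lambda$.

*Proof.* Let $w^r$ be the conditional expectation of $w$ given $(y,\gamma|_{B_r})$. Apply the symmetric form of Proposition 2.2 on each convex set $Q'\times B_r^k$. This gives a Borel function $g^r$ of $(y,\gamma|_{B_r})$, $\lambda$-Lipschitz on each of these sets, with
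$$m(w^r\ne g^r)\le4\mathcal S_r(w^r)/\lambda\le4\mathcal S_r(w)/\lambda.$$

A displacement of finitely many points takes place inside $B_r$ once $r$ is large. So Lemma 2.1 applies with $\mathsf d=\lambda d_0$, along a sequence $r\to\infty$ realising $\mathcal S(w)$. It gives a Borel set $A$, with $m(Y\setminus A)\le4\mathcal S(w)/\lambda$, on which $w$ is $\lambda$-Lipschitz for $d_0$.

It remains to pass from $d_0$ to $d$. This is a form of the Sobolev-to-Lipschitz property (compare [DS]), and we prove it directly. For $M\in\mathbb N$, let $g_M$ be the truncation to $[-M,M]$ of
$$p\mapsto\inf_{p'\in A}\big(w(p')+\lambda d_0(p,p')\big).$$
Its strict sublevel sets are analytic, so $g_M$ is universally measurable. It is $\lambda$-Lipschitz for $d_0$, and on $A$ it equals the truncation of $w$.

Choose $r_M\ge M^2$ with $\|P_{r_M}g_M-g_M\|_{L^1(m)}\le2^{-M}$. Put $g=\limsup_MP_{r_M}g_M$ where this is finite, and $g=0$ elsewhere. Then $g$ is Borel and equals $w$ a.e. on $A$. By Lemma 4.1(1), on each class of points at finite mutual $d$-distance the upper limit is either $\lambda$-Lipschitz or identically infinite. So $g$ is $\lambda$-Lipschitz. ∎

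## 5. Covering the boundary by Lipschitz graphs

Let $E$ have finite perimeter, and write $\mu=|D1_E|$ and $\sigma=\sigma_{1_E}$. We follow the classical scheme of Lipschitz approximation under small excess. Proposition 4.2 takes the place of the maximal function estimate.

**Proposition 5.1.** For all $\varepsilon,\delta>0$ there are a compact set $K$ and $s>0$ such that $\mu(\Upsilon\setminus K)<\delta$, $|\sigma|=1$ on $K$, and
$$|\langle\sigma(\mathbf x),h\rangle|\le2\varepsilon|h|,\qquad|\sigma(\mathbf x+h)-\sigma(\mathbf x)|\le2\varepsilon$$
whenever $[\mathbf x],[\mathbf x+h]\in K$ and $|h|\le s$.

*Proof.* Fix a small $\kappa>0$.

*Step 1: cells with small total excess.* Let $Q\subset B_r^k$ be an open cube, of any orientation, whose permuted copies are pairwise disjoint. Let $e$ be a unit vector along one of its edges. The associated *cell* is
$$Z=\{[\mathbf x]+\eta:\ \mathbf x\in Q,\ \eta(B_r)=0\}\cong Q\times\{\eta(B_r)=0\}.$$
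We regard $e$ as a unit vector field on $Z$ that vanishes at the points of $\eta$. The *excess* of the cell is
$$\operatorname{Exc}(Z)=\int_Z|\sigma-e|\,d\mu.$$

We claim that there is an $r$, with $\mu(\gamma(\partial B_r)>0)=0$, that has the following property. For every $l_0>0$ there are countably many disjoint cells $Z_a$ of side at most $l_0$ with
$$\mu\Big(\Upsilon\setminus\bigcup_aZ_a\Big)+\sum_a\operatorname{Exc}(Z_a)\le\kappa.\tag{5.1}$$

Put $\kappa'=\kappa/(2+\mu(\Upsilon))$, and choose a test field $V$ with $\int|\sigma-V|\,d\mu\le\kappa'$. Choose $r$ so that $V$ and its inner functions are supported in $B_r$, and so that $\mu(\gamma(\partial B_r)>0)=0$. The last condition holds for a.e. $r$ by Fubini's theorem. Then $V_{(k,\eta)}=V^k$ is continuous on $B_r^k$ and independent of $\eta$.

Let $\mu^k$ be the symmetric measure on $B_r^k$ induced by $\mu$ on $\{\gamma(B_r)=k\}$. Consider the open set where $V^k\ne0$ and the $k$ points are distinct. Cover it by countably many balls contained in it, such that each ball has $\mu^k$-null boundary, is disjoint from its other permuted copies, and has $V^k/|V^k|$ within $\kappa'$ of a constant unit vector $e$.

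From each ball remove the closures of all permuted copies of the preceding balls. Split the remaining open set, up to a null set, into dyadic cubes of side at most $l_0$. Use a grid with an axis along $e$, translated so that its faces are $\mu^k$-null.

The resulting cells are disjoint and cover $\mu$-almost all of $\{|V|\ne0\}$. On that set $|\sigma-V/|V||\le2|\sigma-V|$, while on its complement $|\sigma-V|=1$. This proves (5.1).

Next choose $r'>r$ with $\mu(\gamma(B_{r'}\setminus B_r)>0)\le\kappa$. Choose $\phi\in C_c^\infty(B_{r'};[0,1])$ equal to $1$ near $\overline B_r$, and put
$$\chi(\eta)=1-\max_{x\in\eta}\phi(x),\qquad\Lambda=\operatorname{Lip}\phi,$$
with $\chi=1$ on the empty configuration. Then $\chi$ is $\Lambda$-Lipschitz. Finally, choose $l_0$ with $\Lambda l_0\,\mu(\Upsilon)\le\kappa$, and take cells as in (5.1).

*Step 2: two graphs in each cell.* Fix a cell $Z$. Use orthonormal coordinates $(t,y)$ in which $Q=(0,l)\times Q'$ and $e$ is the $t$-direction. Let $Y$ and $m$ be as in §4.3, and put $Y_0=Q'\times\{\eta(B_r)=0\}$. Then $Z=(0,l)\times Y_0$. Write $u(t,p)$ for $1_E$ in these coordinates.

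For $R>r'$ and $z=(j,\zeta)$ with $\zeta(B_R)=0$, put $O_z=(B_R\setminus\overline B_r)^j$. Define $u_z(t,y,\mathbf x')=u(t,y,[\mathbf x']+\zeta)$ on $Q\times O_z$.

Configurations with a point on $\partial B_r$ are null for $\mu$, hence for $\mu_R$. Apart from these, the preimage of $Z$ in $B_R^{k+j}$ consists of $(k+j)!/j!$ disjoint permuted copies of $Q\times O_z$. So (3.3) gives
$$\int_Z\langle V,\sigma\rangle\,d\mu=\int\!\!\int_{Q\times O_z}V\cdot dDu_z\,d\nu_R(z)\tag{5.2}$$
for every $V$ that vanishes outside $B_R$ and has $|V|$ bounded.

Let $\perp$ denote the component orthogonal to $e$. In (5.2) take $V=\sigma_R^\perp/|\sigma_R^\perp|$, with $V=0$ where $\sigma_R^\perp=0$. Since $\langle V,\sigma\rangle=\langle V,\sigma-e\rangle$, we obtain
$$\int|D^\perp u_z|(Q\times O_z)\,d\nu_R\le\operatorname{Exc}(Z).\tag{5.3}$$

Taking scalar multiples of $e$ shows that $\langle\sigma,e\rangle\mu=\langle\sigma_R,e\rangle\mu_R$ on $Z$. The positive and negative parts of this measure are therefore the $\nu_R$-integrals of $(D_tu_z)^\pm$.

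Now slice in the direction $e$ [AFP, §3.11]. For $m$-a.e. $p\in Y_0$, the function $u(\cdot,p)$ agrees a.e. with a $\{0,1\}$-valued step function. Let $\mathcal J(p)$ be its set of jumps, $N(p)$ their number, and $N^-(p)$ the number of downward jumps. For Borel $A\subset Z$,
$$\int_A|\langle\sigma,e\rangle|\,d\mu=\int_{Y_0}\#\{t\in\mathcal J(p):(t,p)\in A\}\,dm.\tag{5.4}$$
Moreover
$$\int_{Y_0}N\,dm\le\mu(Z),\qquad\int_{Y_0}N^-dm=\int_Z\langle\sigma,e\rangle^-d\mu\le\operatorname{Exc}(Z).\tag{5.5}$$

On $Y_0$ define
$$f(p)=\int_0^lu(t,p)\,dt,\qquad w=\chi\cdot\min(f,\,l-f),$$
and put $w=0$ on $Y\setminus Y_0$. Because of the factor $\chi$, each slice $w_z$ vanishes near the complement of $Q'\times O_z$ in $Q'\times B_R^j$. On $Q'\times O_z$, the chain and product rules give
$$|Dw_z|\le|Df_z|+\Lambda\min(f_z,l-f_z)\,dy\,d\mathbf x'.$$
The measure $|Df_z|$ is at most the projection of $|D^\perp u_z|$. Also $\min(f,l-f)\le lN$, since $f\in\{0,l\}$ when $N=0$. By (5.3) and (5.5),
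$$\mathcal S(w)\le\operatorname{Exc}(Z)+\Lambda l\,\mu(Z).$$

Proposition 4.2 gives a Borel $\varepsilon$-Lipschitz function $g$ on $Y$ with $m(w\ne g)\le4\mathcal S(w)/\varepsilon$. Consider the following subsets of $Z$:
$$\Gamma^+=\{t=g(p)\},\qquad\Gamma^-=\{t=l-g(p)\},\qquad A=\{\chi=1\}\setminus(\Gamma^+\cup\Gamma^-).$$

If $N(p)=1$, the jump is at $f(p)$ or at $l-f(p)$. It can then belong to $A$ only if $w(p)\ne g(p)$. If $N(p)\ge2$, then $N(p)\le3N^-(p)$, because upward and downward jumps alternate. Since $1\le|\langle\sigma,e\rangle|+|\sigma-e|$, formulas (5.4) and (5.5) give
$$\mu(A)\le4\operatorname{Exc}(Z)+\frac4\varepsilon\big(\operatorname{Exc}(Z)+\Lambda l\,\mu(Z)\big).\tag{5.6}$$

*Step 3: summation.* The parts of the cells where $\chi\ne1$ have total mass at most $\kappa$. The parts where $|\sigma-e_a|>\varepsilon$ have total mass at most $\kappa/\varepsilon$. By (5.1) and (5.6), the sets
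$$\Gamma_a^\pm\cap\{|\sigma|=1,\ |\sigma-e_a|\le\varepsilon\}$$
cover all but $6\kappa+9\kappa/\varepsilon$ of the mass of $\mu$. We choose $\kappa$ so that this is less than $\delta$.

By inner regularity there are finitely many disjoint compact sets $K_b$, each contained in one of these sets, whose union $K$ satisfies $\mu(\Upsilon\setminus K)<\delta$. We may also require that on each $K_b$ the cube coordinate stays a positive distance from the boundary of its cube.

Disjoint compact sets have positive $d$-distance. Indeed, if $\gamma_j\to\gamma$ vaguely and $d(\gamma_j,\gamma_j')\to0$, then $\gamma_j'\to\gamma$ vaguely. So if $[\mathbf x],[\mathbf x+h]\in K$ and $|h|\le s$ with $s$ small, both configurations lie in the same $K_b$.

Relabel so that $(x_1,\dots,x_k)\in Q$. For small $s$ we also have $(x_i+h_i)_{i\le k}\in Q$, and these are all the points of $[\mathbf x+h]$ in $B_r$. The $t$-coordinates of the two configurations differ by $\langle e,h\rangle$, and their $p$-coordinates are at distance at most $|h|$. They lie on one $\varepsilon$-Lipschitz graph, so $|\langle e,h\rangle|\le\varepsilon|h|$. Both $\sigma(\mathbf x)$ and $\sigma(\mathbf x+h)$ are within $\varepsilon$ of $e$. The two required estimates follow. ∎

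## 6. Proof of Theorem C

Apply Proposition 5.1 with parameters $1/j$ and $2^{-j}\delta$ for $j\ge1$, and let $K$ be the intersection of the resulting compact sets. Then $\mu(\Upsilon\setminus K)<\delta$. Taking a concave majorant, we find a continuous, concave, nondecreasing function $\omega:[0,\infty)\to[0,2]$ with $\omega(0)=0$ such that
$$|\langle\sigma(y),z-y\rangle|\le|z-y|\,\omega(|z-y|),\qquad|\sigma(z)-\sigma(y)|\le\omega(|z-y|)\tag{6.1}$$
for all labellings $y,z$ of elements of $K$ with $z-y\in\ell^2$.

These are Whitney's conditions. The corresponding extension theorem in Hilbert space is known. We give a version of the envelope construction of Azagra and Mudarra [AM] that makes measurability and symmetry evident.

**The construction on one leaf.** Fix a leaf $\mathbf x+\ell^2$ in which the set $S$ of labellings of elements of $K$ is nonempty. For $y\in S$ and $x$ in the leaf put
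$$p_y^\pm(x)=\langle\sigma(y),x-y\rangle\pm12\int_0^{|x-y|}\omega.$$
These functions are $25$-Lipschitz. By concavity of $\omega$, the map $h\mapsto\omega(|h|)h/|h|$ has modulus of continuity $3\omega$. So $\nabla p_y^\pm$ has modulus $36\omega$.

We have $p_z^-\le p_y^+$ for all $y,z\in S$. Indeed, with $s=\max(|x-y|,|x-z|)$, condition (6.1) gives
$$\langle\sigma(z),x-z\rangle-\langle\sigma(y),x-y\rangle=\langle\sigma(z)-\sigma(y),x-y\rangle+\langle\sigma(z),y-z\rangle\le3s\,\omega(2s)\le12\int_0^s\omega.$$

For $t\in[0,1]$ and $h\in\ell^2$ set
$$\Delta_{t,h}u(x)=t\,u(x+(1-t)h)+(1-t)\,u(x-th)-u(x),\qquad\mathcal E_{t,h}=36\,t(1-t)\,|h|\,\omega(|h|).$$
The modulus of the gradients gives $|\Delta_{t,h}p_y^\pm|\le\mathcal E_{t,h}$. Define
$$G_0=\inf_{y\in S}p_y^+,\qquad G_{j+1}=\inf_{t,h}\big(G_j+\Delta_{t,h}G_j+\mathcal E_{t,h}\big).\tag{6.2}$$

The sequence decreases, as the choice $h=0$ shows. By induction $G_j\ge p_z^-$ for every $z\in S$, because $\Delta_{t,h}p_z^-\ge-\mathcal E_{t,h}$.

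Each $G_j$ is $25$-Lipschitz and satisfies $\Delta_{t,h}G_j\le\mathcal E_{t,h}$ for all $t,h$. This is because both properties are preserved by translations, convex combinations, addition of constants and real-valued infima.

The limit $G$ inherits these properties. Passing to the limit in (6.2) also gives $\Delta_{t,h}G\ge-\mathcal E_{t,h}$. Thus $|\Delta_{t,h}G|\le\mathcal E_{t,h}$.

**Differentiability.** Evaluating the last inequality at $x+th$ gives
$$\Big|G(x+h)-G(x)-\frac{G(x+th)-G(x)}t\Big|\le36\,|h|\,\omega(|h|),\qquad0<t\le1.$$
Applied to small multiples of $h$, this shows that the difference quotients are Cauchy. Their limit $G'(x;h)$ is Lipschitz in $h$. Rescaling $|\Delta_{t,h}G|\le\mathcal E_{t,h}$ shows that it is affine in $h$, hence linear. Therefore $G$ is Fréchet differentiable, with
$$|G(x+h)-G(x)-\langle\nabla G(x),h\rangle|\le36\,|h|\,\omega(|h|).$$

Apply this to the three increments between $x$, $x+h$ and $x+h+h'$, where $|h'|=|h|$. We get
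$$|\nabla G(x+h)-\nabla G(x)|\le216\,\omega(|h|).$$
Since $p_y^-\le G\le p_y^+$, we have $G(y)=0$ and $\nabla G(y)=\sigma(y)$ for $y\in S$.

**Symmetry and measurability.** Carry out the construction on every leaf that contains a labelling of an element of $K$, and put $G=1$ on the other leaves. The construction commutes with relabelling, so $G$ is a function on $\Upsilon$.

In the standard Borel space of labellings, the union of the leaves of the first kind and the sets $\{G_0<c\}$ are projections of Borel sets. They are therefore analytic. By continuity, the infimum over $(t,h)$ in (6.2) can be taken over a fixed countable dense set. So $G$ is universally measurable on labellings. Composing with a Borel choice of labelling shows that it is universally measurable on $\Upsilon$. ∎

## 7. Proof of Theorem D

Choose $\xi_i\in X^*$ that separate points and form the coordinates of an orthonormal basis of $H$. For each $j$ write $X=\mathbb R^j\times X_j$ and $\mathsf g=\varphi_j\,d\mathbf x\otimes\mathsf g_j$, where $\varphi_j$ is the standard Gaussian density.

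Recall from [AMMP] that a function $u\in L\log^{1/2}L$ is in $BV(X,\mathsf g)$ if there are a finite measure $\mu=|Du|$ and a unit $H$-valued field $\sigma$ such that
$$\int u\,(\partial_i\Theta-\xi_i\Theta)\,d\mathsf g=-\int\Theta\,\sigma_i\,d\mu$$
for all $i$ and all cylindrical $\Theta$ of class $C_b^1$.

**Slices.** For $z\in X_j$ put $u_z=u(\cdot,z)$. For bounded Borel $V:X\to\mathbb R^j$ we have the known slicing formula (see [H, AMP])
$$\int\langle V,\sigma\rangle\,d\mu=\int\!\!\int_{\mathbb R^j}\varphi_j\,V(\cdot,z)\cdot dDu_z\,d\mathsf g_j(z).\tag{7.1}$$

Here is the short argument. By a monotone class argument, the defining identity holds for fields $\Theta(z)W(\mathbf x)$ with $\Theta$ bounded Borel and $W\in C_c^1(\mathbb R^j;\mathbb R^j)$. Gluing as in Lemma 3.1 gives
$$\int\!\!\int\varphi_j\,d|Du_z|\,d\mathsf g_j\le\mu(X).\tag{7.2}$$
The two sides of (7.1) are then integrals against finite vector measures that agree on such products. So they are equal.

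**Lusin approximation.** Fix $k\ge0$ and a cube $Q'$. Put $Y=Q'\times X_k$ and $m=dy\otimes\mathsf g_k$. Give $Y$ the extended distance $d$ that is the $\ell^2$-product of the Euclidean and Cameron–Martin distances. For a Borel function $w\in L^1(m)$ let
$$\mathcal S(w)=\liminf_j\int\!\!\int_{Q'\times\mathbb R^{j-k}}\varphi_{j-k}\,d|Dw_z|\,d\mathsf g_j(z).$$
We claim that Proposition 4.2 holds in this setting.

Apply Proposition 2.2 on $Q'\times\mathbb R^{j-k}$ to the conditional expectation $\int w_z\,d\mathsf g_j(z)$. The resulting functions are already $\lambda$-Lipschitz for $d$. By martingale convergence and Lemma 2.1, $w$ is $\lambda$-Lipschitz on a Borel set $A$ with $m(Y\setminus A)\le4\mathcal S(w)/\lambda$.

After removing a null set, $A$ is a countable union of compact sets on which $w$ is continuous. Since $d$ is lower semicontinuous, the function $\inf_{p'\in A}(w(p')+\lambda d(\cdot,p'))$ is a countable infimum of lower semicontinuous functions. It is therefore Borel. Setting it equal to $0$ on the classes where it is infinite proves the claim.

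Taking $k=0$ and $Q'$ a point, and using (7.2), proves assertion (1).

**Graphs.** Now let $u=1_E$. Approximate $\sigma$ in $L^1(\mu)$ by a continuous $\mathbb R^k$-valued function of $\xi_1,\dots,\xi_k$. Step 1 of Proposition 5.1, without permutations, gives disjoint cells $Z=Q\times X_k$ satisfying (5.1). We take the cubes so small that $c\le\varphi_k\le2c$ on $Q$, for some constant $c=c(Q)>0$.

On a cell put $\tilde\mu=\mu/\varphi_k$. For $j\ge k$, formula (7.1) gives
$$\int_Z\langle V,\sigma\rangle\,d\tilde\mu=\int\!\!\int_{Q\times\mathbb R^{j-k}}\varphi_{j-k}\,V\cdot dDu_z\,d\mathsf g_j(z).$$
This is (5.2) with a weight that does not depend on the coordinates of $Q$. Hence (5.3)–(5.5) hold with this weight and with $\tilde\mu$ in place of $\mu$.

Step 2 now applies with $Y_0=Y$, $\chi=1$ and $\Lambda=0$. It gives two $\varepsilon$-Lipschitz graphs with
$$\mu\big(Z\setminus(\Gamma^+\cup\Gamma^-)\big)\le2c\Big(4+\frac4\varepsilon\Big)\int_Z|\sigma-e|\,d\tilde\mu\le\Big(8+\frac8\varepsilon\Big)\operatorname{Exc}(Z).$$
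Each graph function extends to all of $\ker\hat e$: extend it by continuity to $\overline{Q'}\times X_k$, and compose with the nearest-point projection onto $\overline{Q'}$. Summing over the cells and letting $\kappa\to0$ along a sequence proves assertion (2).

Finally, $H$ embeds continuously in $X$, so disjoint compact sets have positive Cameron–Martin distance. Step 3 of Proposition 5.1 and Section 6 therefore apply on the leaves $x+H$, with no relabelling needed. This proves assertion (3). ∎
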